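\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{teo}{Theorem}[section]
\newtheorem{defi}[teo]{Definition}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prob}[teo]{Problem}
\newtheorem{ass}[teo]{Assumption}
\def\R{\mathbb{R}}
\def\pd{\partial}
\def\E{\mathcal{E}}
\def\eps{\varepsilon}
\def\dH{{\rm dist}_{H}}
\numberwithin{equation}{section}

\title{A finite element scheme for motion by curvature of networks that converges with optimal order through topological changes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A semi-discrete finite element scheme is proposed for planar networks that move by curvature, and error estimates are proved that remain valid when the topology changes. The edges are approximated by curves with piecewise linear tangent angle. The angle condition in the triple junctions, the dissipation law for the length and the von Neumann--Mullins law hold exactly, and no regularisation is used. The scheme detects neighbour switchings and vanishing two- or three-sided grains from its own data and resolves them by local surgery. If the exact flow undergoes finitely many non-degenerate events of these kinds, then the scheme performs the same sequence of events, locates them in time up to $O(h^2)$, and has an error $O(h^2)$ in position and tangent before, between and after them. The proof rests on a stability estimate for an area potential whose constant does not deteriorate at self-similar singularities.
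\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

This paper is about the approximation of planar networks whose edges move with normal velocity equal to their curvature,
\begin{equation}\label{eq:flow}
 V=\kappa ,
\end{equation}
and meet in triple junctions at which the unit tangents pointing into the edges satisfy Herring's condition
\begin{equation}\label{eq:herring}
 \tau^{(1)}+\tau^{(2)}+\tau^{(3)}=0 .
\end{equation}
This is the basic model of grain growth in two dimensions. The area of a grain with $n$ sides obeys the von Neumann--Mullins law \cite{Mul}
\begin{equation}\label{eq:vN}
 A'=\tfrac{\pi}{3}(n-6),
\end{equation}
so a network containing a grain with fewer than six sides cannot stay smooth. Edges shrink to points and reappear with other neighbours, and grains vanish. The network coarsens only through these events, and every simulation of grain growth has to pass them.

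For a single closed curve, error estimates for parametric finite elements go back to \cite{Dzi,DD}. They were recently obtained for the original Barrett--Garcke--N\"urnberg scheme as well \cite{Li,Rao}. Schemes for networks were proposed in \cite{BW,BGN}. Their analysis is harder, because a junction can only move if the edges slide tangentially. Pozzi and Stinner \cite{PS} overcame this for three curves by adding a small multiple $\epsilon$ of the Dirichlet energy to the length, and they proved first order convergence in $H^1$ of a semi-discrete scheme. Their estimate is for the perturbed flow, its constants blow up as $\epsilon\to0$, and it holds while the solution is smooth. They leave the detection and accurate simulation of singularities as a problem for future work.

Front tracking codes with rules for topological changes have long been in use \cite{FTHW,KLT,LMS}, but we do not know of an error estimate for any of them past such a change. Thresholding handles the changes automatically; the convergence result in \cite{LO} is conditional, for subsequences, and without a rate. For the continuum problem, quantitative stability was proved up to the first singularity in \cite{FHLS}, and past the disappearance of a round phase without junctions in \cite{FHMM}.

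Our scheme uses edges that consist of circular arcs and have a continuous tangent. Condition \eqref{eq:herring} is imposed exactly, and each arc is required to sweep area at a rate equal to its turning angle. The tangent angle and the length are the unknowns, as in \cite{HLS}, and the aim of reproducing \eqref{eq:vN} is taken from \cite{LMS}. An edge is switched when its length reaches $h^2$, and a grain is removed when its diameter is of order $h^{4/5}$. The \emph{main result} is Theorem~\ref{th:main}. If the exact flow $\Gamma$ has finitely many non-degenerate neighbour switchings and collapses of two- or three-sided grains at times $T_j$, then the discrete network $\Gamma_h$ goes through the same events, and
\begin{equation}\label{eq:mainintro}
 \dH\big(\Gamma_h(t),\Gamma(t)\big)\le Ch^2\Big(\min_j|t-T_j|+h^{8/5}\Big)^{-3/4},\qquad t\in[0,T],
\end{equation}
in the Hausdorff distance. Thus the full order is recovered after every event, and the error is $O(h^2)$ in $L^1(0,T)$.

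The obstacle is that the curvature is of order $|t-T_j|^{-1/2}$ near an event. A Gronwall argument then loses an unspecified power of $h$. We therefore measure the error by a potential $F$ whose increments are the areas between the two networks. Up to quadratic terms, $F$ solves a heat equation with Kirchhoff conditions and \emph{no term of order zero}, so that its $L^2$ norm is not amplified. Stronger norms are recovered from $F$ by parabolic smoothing. The potential is a relative version of the primitive of the Liouville form that Ilmanen, Neves and Schulze \cite{INS} carried over from Lagrangian mean curvature flow to networks. A disturbance of diameter $\delta$ that encloses no net area has a potential with $L^2$ norm $\delta^{5/2}$. This explains the scale $h^{4/5}$, and also why our surgeries keep track of areas.

Section~\ref{sec:cont} describes the continuum problem and the assumptions on its solution. The scheme is stated in Section~\ref{sec:fe} and analysed in Section~\ref{sec:conv}. Section~\ref{sec:rem} discusses the parameters and the limits of the result.

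%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Continuum problem, network evolution}\label{sec:cont}

\begin{defi}
A \emph{network} consists of finitely many edges $u^{(i)}:[0,1]\to\R^2$, each parametrised with constant speed $L^{(i)}>0$. Each end of an edge is either a fixed end point of the network or one of the three ends forming a triple junction, where \eqref{eq:herring} holds.
\end{defi}

We omit the index $i$ where possible. We write $u_x=L\tau$, $\tau=(\cos\theta,\sin\theta)$, $\nu=\tau^\perp$, $ds=L\,dx$, $\kappa=\theta_s$, and $a\times b=a^\perp\cdot b$. A function on the network is a collection of functions on the edges. Integrals without limits are summed over the edges, and $\|\cdot\|$ is the norm of $L^2(ds)$.

A function is \emph{continuous} if its three values agree at every junction. It is \emph{balanced} if it vanishes at the fixed end points and its values sum to zero at every junction, values at $x=1$ being counted with a minus sign. By \eqref{eq:herring}, the normal and tangential components of a continuous vector field that vanishes at the fixed end points are balanced. Moreover
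\begin{equation}\label{eq:parts}
 \int \phi_x v\,dx=-\int\phi\,v_x\,dx\qquad\text{if $\phi$ is continuous and $v$ is balanced.}
\end{equation}
For any moving network write $u_t=V\nu+\lambda\tau$. Then $V$ and $\lambda$ are balanced and $\theta_t$ is continuous. Differentiating $u_x=L\tau$ gives
\begin{gather}
 L\theta_t=V_x+\lambda\theta_x, \label{eq:kin1}\\
 L_t=\lambda(1)-\lambda(0)-\int_0^1\theta_xV\,dx,\qquad
 \lambda(x)=\lambda(0)+xL_t+\int_0^x\theta_xV\,dx'. \label{eq:kin2}
\end{gather}
At a junction whose edges are oriented away from it and numbered counterclockwise,
\begin{equation}\label{eq:kin3}
 \lambda^{(i)}=(V^{(i-1)}-V^{(i+1)})/\sqrt3 .
\end{equation}
Hence $\lambda$ and $L_t$ are determined by $\theta_x$ and $V$. The \emph{grains} of an embedded network are the bounded components of its complement.

The events are described by self-similar flows; see \cite{MNPS} for a survey. For $n=2,3$ there is a self-similarly shrinking network that consists of one convex $n$-sided grain with dihedral symmetry and $n$ radial half-lines \cite{CG}. Let $\mathcal M_n$ be this flow for $t<0$, continued for $t\ge0$ by the static line ($n=2$) or the static triod ($n=3$).

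When a horizontal edge collapses with bounded curvature, the four adjacent edges become tangent to the cross $|y|=\sqrt3|x|$. There is a unique connected self-similarly expanding tree that flows out of this cross \cite{MS,INS,MNPS}; we call it $\mathcal M_\times$. It consists of the curves $|y|=U(|x|,t)$ and the vertical segment between the points $(0,\pm U(0,t))$, where $U(x,0)=\sqrt3x$ and
\begin{equation}\label{eq:graph}
 U_t=(\arctan U_x)_x\quad(x,t>0),\qquad U_x(0,t)=1/\sqrt3 .
\end{equation}
A flow $\Gamma$ is \emph{modelled on} $\mathcal M$ at $(p_j,T_j)$ if, as $\delta\to0$, the flows $\delta^{-1}(\Gamma(T_j+\delta^2t)-p_j)$ converge to a rotated copy of $\mathcal M$, smoothly and with multiplicity one, on compact subsets of space-time that do not contain the origin.

\begin{ass}\label{ass}
There are times $0<T_1<\dots<T_{j_0}<T$ and points $p_j$, different from the fixed end points, such that the embedded networks $\Gamma(t)$, $t\in[0,T]$, form a smooth solution of \eqref{eq:flow}, \eqref{eq:herring} away from the points $(p_j,T_j)$. At each of these, one of the following occurs.
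\begin{itemize}
\item[(S)] \emph{Neighbour switching.} As $t\uparrow T_j$, one edge joining two junctions shrinks to $p_j$ with $\limsup L_t<0$. The other lengths stay bounded below and the curvature stays bounded. For $t\ge T_j$ the flow is modelled on $\mathcal M_\times$.
\item[(V)] \emph{Vanishing grain.} The flow is modelled on $\mathcal M_n$ with $n\in\{2,3\}$. If $n=2$, the two edges attached to the grain are distinct and become one edge.
\end{itemize}
\end{ass}

Case (S) is the standard transition of \cite{MNP}, continued as in \cite{INS,LMPS}, with the non-degeneracy condition that the edge does not collapse at zero speed.

Let $r=|t-T_j|^{1/2}$ be small, with $t>T_j$ in case (S). Scaling back the convergence to the model shows that $\Gamma(t)$ has length at most $Ca$ in $B_a(p_j)$, and that
\begin{equation}\label{eq:scale}
 |\pd_s^m\kappa|\le C_m\,(r+|u-p_j|)^{-1-m},\qquad L\ge cr .
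\end{equation}
In particular $\|\pd_s^m\kappa\|\le C_mr^{-m-1/2}$. Before a switching, the regularity that we need is automatic.

\begin{lem}\label{lem:reg}
In case {\rm(S)}, $\pd_s^m\kappa$ remains bounded as $t\uparrow T_j$ for $m\le3$.
\end{lem}

\begin{proof}
We adapt the integral estimates of \cite{MNT} to a short edge. Write $\kappa_m=\pd_s^m\kappa$. Let $P_{a,b}$ denote any polynomial in $\kappa_0,\dots,\kappa_b$ whose monomials contain at most $a$ derivatives in total. At a junction it may involve all three edges, and hence $\lambda$ by \eqref{eq:kin3}. The normal time derivative of $\kappa_m$ is $\kappa_{m+2}+P_{m,m}$. At a junction with all edges oriented away from it we therefore have
\begin{gather*}
 \theta_t=\kappa_1+P_{0,0},\qquad \theta_{tt}=\kappa_3+P_{2,2},\qquad\theta_{ttt}=\kappa_5+P_{4,4},\\
 \kappa_t=\kappa_2+P_{1,1},\qquad\kappa_{tt}=\kappa_4+2\lambda\kappa_3+P_{3,2}.
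\end{gather*}
The functions in the first line are continuous, and those in the second are balanced. Since $\sum\lambda=0$, it follows that $S:=\sum\kappa_4=P_{3,2}$ and
\[
 \textstyle\sum\kappa_4\kappa_5=\theta_{ttt}S+P_{8,4}=(\theta_{tt}S)_t+P_{8,4}.
\]
At a fixed end point $\lambda=\kappa=\kappa_2=\kappa_4=0$. Thus, with a sum $Q$ of junction terms $P_{6,3}$,
\begin{equation}\label{eq:k4}
 \frac{d}{dt}\big(\|\kappa_4\|^2+Q\big)=-2\|\kappa_5\|^2+\int P_{8,4}\,ds+\sum_{\rm junctions}P_{8,4}.
\end{equation}
Put $a=(1+\|\kappa_5\|)^{-2/9}$. We claim that $|\kappa_m|\le Ca^{-m}$ for $m\le4$. On the edges whose length is bounded below, and on the short edge if its length is at least $a$, this follows from the bound on $\kappa$ by interpolation on intervals of length comparable to $a$. Otherwise the junction relations give the claim at an end of the short edge, successively for $m=1,\dots,4$. Taylor's formula, with $\int|\kappa_5|\,ds\le a^{1/2}\|\kappa_5\|\le a^{-4}$ on that edge, extends it to the whole edge.

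Hence $|P_{8,4}|\le C(1+\|\kappa_5\|)^{16/9}$, and \eqref{eq:k4} is bounded above. The same argument one order lower gives $|\kappa_m|\le C(1+\|\kappa_4\|)^{2m/7}$ for $m\le3$, so that $|Q|\le C(1+\|\kappa_4\|)^{12/7}$. Therefore $\|\kappa_4\|$ is bounded, and so are the $\kappa_m$ with $m\le3$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Finite elements and semi-discrete problem}\label{sec:fe}

Each edge carries a partition of $[0,1]$ into elements, initially of size at most $h$. Let $I_h$ be the piecewise linear Lagrange interpolant and $\Pi$ the elementwise mean. A \emph{discrete network} is a network whose angle $\theta_h$ is continuous and piecewise linear on each edge. Its quantities carry the index $h$. Its grains are defined through the underlying planar graph, and their areas are the signed areas enclosed by their boundaries.

Between surgeries the partitions are fixed, and the law of motion is
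\begin{equation}\label{eq:scheme}
 \Pi V_h=\kappa_h .
\end{equation}
By \eqref{eq:parts} and \eqref{eq:kin1} it implies the Galerkin equation
\[
 \int L_h\theta_{ht}\phi_h+L_h^{-1}\theta_{hx}\phi_{hx}\,dx=\int\lambda_h\theta_{hx}\phi_h\,dx
\]
for all continuous, piecewise linear $\phi_h$.

\begin{prop}\label{prop:ode}
There is an absolute constant $c_*>0$ with the following property. A solution of \eqref{eq:scheme} exists, is unique and can be continued as long as the edge lengths stay bounded below and $\bar h\int\kappa_h^2\,ds_h\le c_*$, where $\bar h$ is the length of the longest arc. The total length decreases at the rate $\int\kappa_h^2\,ds_h$, and \eqref{eq:vN} holds exactly.
\end{prop}

\begin{proof}
Suppose there are $n_e$ edges, $n_3$ junctions, $n_1$ fixed end points and $N$ elements, so that $2n_e=3n_3+n_1$. The unknowns are the nodal angles (one per junction), the lengths and the positions of the junctions. Their number is $(N-n_e+n_3+n_1)+n_e+2n_3=N+2n_e$. Their time derivatives have to satisfy $N+2n_e$ linear equations, namely \eqref{eq:scheme} and the derivatives of the constraints $u_h(1)-u_h(0)=L_h\int_0^1\tau_h\,dx$.

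Consider a solution of the homogeneous system, dropping the index $h$. Then $\Pi V=0$, so $\int\theta_tV_x\,dx=-\int\theta_{tx}V\,dx=0$. By \eqref{eq:kin1}, $\|V_s\|\le\|\kappa\|\,\|\lambda\|_\infty$. As $V$ has a zero in every element, \eqref{eq:kin2} and \eqref{eq:kin3} give
\[
 \|\lambda\|_\infty\le C(\|V\|_\infty+\|\kappa\|\,\|V\|)\le C(\bar h^{1/2}+\bar h\|\kappa\|)\|V_s\| .
\]
For small $c_*$ we get $V=\lambda=0$. The scheme is thus a smooth system of ordinary differential equations that preserves the constraints. The total length has derivative $-\int\kappa_hV_h\,ds_h=-\int\kappa_h^2\,ds_h$. Under the stated conditions the unknowns therefore stay in a compact set, modulo translations and multiples of $2\pi$, and the solution can be continued. Finally, $V_h$ and $\kappa_h$ have the same integral over each edge, which gives \eqref{eq:vN}.
\end{proof}

We start from a discrete network with the same vertices as $\Gamma(0)$ and with
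\begin{equation}\label{eq:init}
 \|\theta_h-I_h\theta\|_{H^1}+|L_h-L|\le Ch^2 .
\end{equation}
Such a network exists. Indeed, $(I_h\theta,L)$ violates the constraint on each edge by $O(h^2)$. The linearised constraint $(\hat\theta,\hat L)\mapsto\hat L\int_0^1\tau\,dx+L\int_0^1\hat\theta\nu\,dx$, with $\hat\theta(0)=\hat\theta(1)=0$, is onto $\R^2$: a vector orthogonal to its range is parallel to $\tau$ everywhere and orthogonal to $\int_0^1\tau\,dx$, and so vanishes. We choose two smooth variations with independent images and apply the inverse function theorem to their interpolants.

\subsection*{Surgeries}

Given two points and two directions close to that of the chord, there is a unique nearly straight $C^1$ curve with these Hermite data that consists of two circular arcs of equal length. We call it their \emph{biarc}, cf.\ \cite{MW}. Its length and its middle angle solve two equations whose Jacobian is invertible for a segment, so they depend smoothly on the data. If the data come from a piece of length $l$ of a fixed smooth curve, then the angle of that piece is affine up to $O(l^2)$. The biarc then approximates the position, the angle and the curvature up to $O(l^3)$, $O(l^2)$ and $O(l)$.

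Fix once and for all a function $g\in C^\infty([0,\infty))$ with
\begin{equation}\label{eq:template}
 g'=\tfrac1{\sqrt3}\ \text{ near }0,\qquad g(x)=\sqrt3x\ \text{ for }x\ge1,\qquad g(x)>\tfrac{x}{\sqrt3},\qquad\int_0^1\big(g-\sqrt3x\big)\,dx=0 .
\end{equation}
The first three conditions define a convex set on which the integral takes both signs, so such a $g$ exists. With a parameter $K\ge1$ let
\[
 \delta_1=h^{4/5},\qquad\delta_2=Kh^{4/5}.
\]

\medskip\noindent
\textbf{Rule (S$_h$).} Suppose an edge joining two junctions has reached the length $h^2$. Put the origin at one of its ends and the first axis along its tangent there. Cut each of the four adjacent ends at the first node at arclength distance at least $3\delta_1$. Replace the part that is cut out by
\begin{itemize}
\item the segment between the points $(0,\pm\delta_1g(0))$, with $\lceil1/h\rceil$ equal elements;
\item the four curves $|y|=\delta_1g(|x|/\delta_1)$, $|x|\le\delta_1$, divided into pieces of length at most $h$, each piece being replaced by its biarc;
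\item the four biarcs that join the ends of these curves to the cut points.
\end{itemize}

\noindent
\textbf{Rule (V$_h$).} Suppose a grain with $n\in\{2,3\}$ sides has reached the area $\delta_2^2$. Join its corners to a point $p$ by biarcs that continue the outer edges in a $C^1$ way and meet at $p$ at equal angles. The direction of the first biarc at $p$ is that of the first outer edge at its corner. Choose $p$ near the barycentre of the corners such that the grain is divided into $n$ parts of equal area. For $n=2$, take $p$ on the perpendicular bisector of the corners. Delete the sides of the grain, and for $n=2$ merge the two outer edges.

\medskip
In both rules the new arcs are subdivided into elements of length at most $h$, and all other nodes are kept. That the rules are well defined whenever they are invoked is part of Theorem~\ref{th:main}.

\begin{prob}\label{prob}
Starting from a discrete network with \eqref{eq:init}, find $\Gamma_h(t)$, $t\in[0,T]$, by solving \eqref{eq:scheme} and applying {\rm(S$_h$)} or {\rm(V$_h$)} whenever the respective threshold is reached.
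\end{prob}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Convergence analysis}\label{sec:conv}

We write $a\lesssim b$ for $a\le Cb$ with $C$ independent of $h$, of $K$ and of the scale $r$ below. We assume that the elements in $[0,1]$ have size $\lesssim h$. This is preserved by the finitely many surgeries that occur, because the edges which they modify have lengths bounded above and below.

\subsection{Stability on one scale}

The discrete solution at time $t$ is compared with a reference at a time $\sigma(t)$. A dot denotes the derivative of the reference with respect to its own time. The arclength $s$ and the norm $\|\cdot\|$ are those of the reference, and $\|\cdot\|_h$ is the norm of $L^2(L_h\,dx)$.

\begin{defi}\label{def:ref}
A \emph{reference at scale} $r\in(0,1]$ is a smooth time dependent pair $(\theta,L)$ on the graph of $\Gamma_h$, not necessarily coming from a network, with the following properties. The function $\kappa=\theta_x/L$ is balanced, $\dot\theta$ is continuous, and $\dot L$, $\lambda$ are given by \eqref{eq:kin2}, \eqref{eq:kin3} with $V=\kappa$. Furthermore $c_0r\le L\le C_0$ and
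\[
 r^{\frac12}\|\kappa\|+r\|\kappa\|_\infty+r^{\frac32}\big(\|\kappa_s\|+\|\dot\theta\|\big)+r^2\|\kappa_s\|_\infty+r^{\frac52}\|\dot\kappa\|+r^3\|\dot\lambda\|_\infty+r^{\frac72}\|\dot\theta_{xx}\|\le C_0 .
\]
Its \emph{defect} is $q=\dot\theta-\kappa_s-\lambda\kappa$. We take $\sigma'=1$, with one exception. In the \emph{collapsing case} $r=1$, one edge joining two junctions is exempt from the lower bound on $L$ and satisfies $\dot L\le-c_0$, and $\sigma$ is defined by $L(\sigma(t))=L_h(t)$ on that edge.
\end{defi}

A dynamically chosen time shift also plays a role in \cite{FHMM}. By \eqref{eq:kin2} any reference satisfies $\|\lambda\|_\infty+|\dot L|\lesssim1/r$. For the exact flow, $\dot\theta=\kappa_s+\lambda\kappa$, $\dot\kappa=\kappa_{ss}+\lambda\kappa_s+\kappa^3$ and $\lambda_x=\dot L+L\kappa^2$. Using these identities and differentiating \eqref{eq:kin2}, we see that it is a reference with $q=0$ in three situations: at scale $1$ away from the events; at scale $|\sigma-T_j|^{1/2}$ wherever \eqref{eq:scale} holds; and in the collapsing case before a switching, by Lemma~\ref{lem:reg}.

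The errors are
\[
 \ell=L_h-L,\quad\rho=I_h\theta-\theta,\quad\psi=\theta_h-I_h\theta,\quad w=V_h-\kappa+\lambda\rho,\quad z=\Pi w=\kappa_h-\Pi\kappa+\Pi(\lambda\rho).
\]
The term $\lambda\rho$ removes a consistency error of first order. As $\rho$ vanishes at the nodes, $w$ is balanced. With $|\ell|$ the maximum over the edges, we use the dimensionless quantities
\[
 H=h/r,\qquad X=r^{3/2}\|w_s\|,\qquad Y=r^{1/2}\|z\|+|\ell|/r+H^2 .
\]

\begin{lem}\label{lem:one}
Let $Y$ be sufficiently small. In the collapsing case assume also that $\|z\|^2$ does not exceed the length of the short edge. Then
\begin{gather}
 r\big(\|V_h-\kappa\|_\infty+\|\lambda_h-\lambda\|_\infty+|\ell'|\big)+r^{\frac12}\|V_h-\kappa\|+|\sigma'-1|\lesssim X+Y, \label{eq:vel}\\
 r^{\frac12}\|\psi_s\|\lesssim Y,\qquad r^{\frac32}\|\psi_t\|\lesssim X+Y+r^{\frac32}\|q\|, \label{eq:psi}\\
 \frac{d}{dt}\|z\|_h^2+\frac12\|w_s\|^2\le Cr^{-3}Y^2+C\|q\|^2 . \label{eq:energy}
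\end{gather}
\end{lem}

\begin{proof}
We rescale parabolically so that $r=1$ at the time under consideration, and use no upper bound on $L$ afterwards. Then $\frac12\le L_h/L\le2$, the elements have length $\lesssim H$, and the interpolation estimates give
\[
 \|\rho\|+\|\rho/L\|+\|\rho\|_\infty+\|\dot\rho\|\lesssim H^2 .
\]
On the short edge we have used $\theta_{xx}=L^2\kappa_s$. For every $\alpha>0$,
\begin{equation}\label{eq:agmon}
 \|v\|_\infty\le\alpha\|v_s\|+C_\alpha\|v\| .
\end{equation}
This holds for all $v$ if there is no short edge. Otherwise it holds for balanced or continuous $v$, since their values at the ends of the short edge are controlled by the adjacent edges.

Put $N=\|w\|_\infty+\|w\|+Y$. As $\|w\|\le\|z\|+CHX$, we have
\begin{equation}\label{eq:N}
 N\le(\alpha+C_\alpha H)X+C_\alpha Y .
\end{equation}
The scheme \eqref{eq:scheme} and $(I_h\theta)_x=L\Pi\kappa$ give
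\begin{equation}\label{eq:err1}
 \psi_x=L_hz+\ell\,\Pi\kappa-L_h\Pi(\lambda\rho).
\end{equation}
Recall that $\ell=0$ on the short edge. Hence $\|\psi_s\|\lesssim Y$ and $\|\kappa_h\|\lesssim1$. On each edge
\[
 \int_0^x(\theta_{hx}V_h-\theta_x\kappa)\,dx'=\rho\kappa+\int_0^x\big(\theta_{hx}(w-\lambda\rho)+\psi_x\kappa-\rho\kappa_x\big)\,dx'=O(N).
\]
Thus $\|\lambda_h-\lambda\|_\infty+|L_h'-\dot L|\lesssim N$ by \eqref{eq:kin2} and \eqref{eq:kin3}. On the short edge $L_h'-\dot L=(\sigma'-1)\dot L$. So in all cases $|\sigma'-1|+|\ell'|\lesssim N$, and \eqref{eq:vel} follows.

Next we subtract $\kappa_x=L\dot\theta-\lambda\theta_x-Lq$ from $V_{hx}=L_h\theta_{ht}-\lambda_h\theta_{hx}$ and add $(\lambda\rho)_x$. The terms $\lambda\rho_x$ cancel, and
\begin{equation}\label{eq:err2}
\begin{split}
 w_x&=L_h\psi_t+\sigma'L_h\dot\rho+(\sigma'L_h-L)\dot\theta+Lq-(\lambda_h-\lambda)\theta_{hx}-\lambda\psi_x+(\dot L+L\kappa^2)\rho\\
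 &=:L_h(\psi_t+b_1),\qquad\|b_1\|\lesssim N+\|q\| .
\end{split}
\end{equation}
This completes the proof of \eqref{eq:psi}. Differentiating \eqref{eq:err1} gives $\psi_{xt}=L_hz_t+L_h'z+Lb_2$, where
\[
 Lb_2=\ell'\Pi\kappa+\sigma'\ell\,\Pi\dot\kappa-L_h'\Pi(\lambda\rho)-\sigma'L_h\Pi(\dot\lambda\rho+\lambda\dot\rho),\qquad\|b_2\|\lesssim N+(1+N)Y\lesssim N .
\]
Since $\psi_t$ is continuous and piecewise linear, \eqref{eq:parts} yields $\int\psi_{xt}z\,dx=\int\psi_{xt}w\,dx=-\int\psi_tw_x\,dx$. With \eqref{eq:err2} this becomes
\[
 \frac12\frac{d}{dt}\|z\|_h^2+\int\frac{w_x^2}{L_h}\,dx=-\frac12\int L_h'z^2\,dx-\int b_2z\,ds+\int b_1w_s\,ds .
\]
Here $|L_h'|\lesssim1+N$ and $\|z\|_\infty\le N$. Also $\int z^2dx\lesssim1$; this is where the hypothesis on the short edge enters. Therefore $\int z^2dx\lesssim\min\{N,N^2\}$, and the right-hand side is $\lesssim N^2+(N+\|q\|)X$. We obtain \eqref{eq:energy} from \eqref{eq:N} by taking first $\alpha$ and then $H\le Y^{1/2}$ small.
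\end{proof}

\begin{cor}\label{cor:gron}
Let $r$ be constant on a time interval of length at most $Rr^2$ that starts at $t_0$. Suppose that $Y_0:=Y(t_0)+r^{3/2}\sup\|q\|$ is sufficiently small, depending on $R$. Then the solution of \eqref{eq:scheme} exists on this interval, and
\[
 \sup Y^2+r^{-2}\int X^2\,dt\le C(R)\,Y_0^2 .
\]
In the collapsing case this holds for $Y_0\lesssim h^2$ and small $h$, as long as $\sigma$ is defined and the short edge has length at least $h^2$.
\end{cor}

\begin{proof}
Apply Gronwall's lemma to $r\|z\|_h^2+r^{-2}\sum\ell^2$, using \eqref{eq:vel} and \eqref{eq:energy}. The resulting bound preserves the hypotheses of Lemma~\ref{lem:one}. It also preserves those of Proposition~\ref{prop:ode}, because $\bar h\|\kappa_h\|_h^2\lesssim H$.
\end{proof}

\subsection{Stability across scales}

In this subsection the reference is the exact flow, $\sigma'=1$, and there is no short edge. Let
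\[
 e=u_h-u=f\nu+\mu\tau,\qquad\varphi=\theta_h-\theta=\psi+\rho,\qquad\zeta=\int_0^xL_h(V_h-\kappa_h)\,dx',\qquad\bar u=\tfrac12(u+u_h).
\]
We choose the branch of $\theta_h$ for which $\varphi$ is small. Then $\varphi$ is continuous, because both networks satisfy \eqref{eq:herring}. By \eqref{eq:scheme}, $\zeta$ vanishes at all nodes. We have
\[
 \pd_t(\bar u_x\times e)-\pd_x(\bar u_t\times e)=u_{hx}\times u_{ht}-u_x\times u_t=L_hV_h-L\kappa=(\varphi+\zeta)_x .
\]
So on each edge there is an \emph{area potential} $F$, unique up to a constant, with
\begin{equation}\label{eq:F}
 F_x=\bar u_x\times e,\qquad F_t=\bar u_t\times e+\varphi+\zeta .
\end{equation}
This computation is valid for any time dependent parametrisations of the two edges. The function $F_t$ is continuous, so \emph{the jumps of $F$ at the junctions are constant in time}. Let $J$ be the largest of their moduli. The error in the area of a grain is, up to sign, the integral of $F_x$ around it. It is therefore $\lesssim J$. We measure the total error by
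\[
 \E=r^{-\frac52}\|F\|+r^{-\frac32}\|f\|+r^{-\frac12}\|\varphi\|+r^{\frac12}\|z\|+H^2 .
\]

\begin{lem}\label{lem:interp}
Let $L_h\le2L$ and let $\E$ be sufficiently small. Then
\begin{equation}\label{eq:int1}
 Y+r^{-1}\|e\|_\infty+\|\varphi\|_\infty\lesssim\E\lesssim r^{\frac12}\|z\|+r^{-\frac52}\|F\|+H^2 .
\end{equation}
For every $\alpha>0$, if $\E$ is sufficiently small depending on $\alpha$, then
\begin{equation}\label{eq:int2}
 \E\le\alpha X+C_\alpha\big(r^{-\frac52}\|F\|+H^2\big).
\end{equation}
\end{lem}

\begin{proof}
Again let $r=1$. From $e_s=(L_h/L)\tau_h-\tau$ we get
\begin{equation}\label{eq:fmu}
 f_s=\frac{L_h}{L}\sin\varphi-\kappa\mu,\qquad\mu_s=\frac\ell L-\frac{L_h}L(1-\cos\varphi)+\kappa f .
\end{equation}
At the vertices $|e|\lesssim\|f\|_\infty$, since the three normals at a junction span $\R^2$. Integrating the second identity over a whole edge, and then over a part of it, gives $|\ell|+\|e\|_\infty\lesssim\|f\|_\infty+\|f\|+\|\varphi\|^2$. The first identity gives $\|f_s\|\lesssim\|\varphi\|+\|e\|_\infty$. By \eqref{eq:agmon},
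\begin{equation}\label{eq:tang}
 |\ell|+\|e\|_\infty\le\alpha\|\varphi\|+C_\alpha\|f\|+C\|\varphi\|^2 .
\end{equation}
Together with \eqref{eq:psi} and \eqref{eq:agmon} this proves the first inequality in \eqref{eq:int1}, and also $\|f_s\|+\|\psi_s\|\lesssim\E$. We have $F_s-f=\frac12\big((e_s\cdot\tau)f-(e_s\cdot\nu)\mu\big)$, with $\|e_s\cdot\tau\|_\infty+\|e_s\cdot\nu\|\lesssim\E$. Hence
\begin{equation}\label{eq:quad}
 \|F_s-f\|+\|f_s-\varphi+\kappa\mu\|\lesssim\E^2 .
\end{equation}

We now use repeatedly that
\begin{equation}\label{eq:ehr}
 v=a_s+b\quad\Longrightarrow\quad\|v\|\le\alpha\|v_s\|+C_\alpha\|a\|+C\|b\| .
\end{equation}
To see this, divide the edges into intervals of length comparable to $\alpha$, and compare $v$ on each of them with its average against a bump function.

Call a quantity \emph{minor} if, for every $\alpha$, it is at most $\alpha\E+C_\alpha(\|F\|+H^2+\E^2)$. By \eqref{eq:quad} and \eqref{eq:ehr} with $(v,a)=(f,F)$, the norm $\|f\|$ is minor. So are $|\ell|$ and $\|e\|_\infty$, by \eqref{eq:tang}. Taking $(v,a)=(\psi,f)$ shows that $\|\psi\|$ and $\|\varphi\|$ are minor. This proves the second inequality in \eqref{eq:int1}. Finally $\|w-\psi_s\|\lesssim HX+|\ell|+H^2$ by \eqref{eq:err1}. Taking $(v,a)=(w,\psi)$ bounds $\|z\|\le\|w\|$ by $(\alpha+CH)X$ plus a minor quantity, and \eqref{eq:int2} follows.
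\end{proof}

The following proposition is the core of the analysis. Its constants do not depend on how many scales are crossed.

\begin{prop}\label{prop:multi}
There are $\eps_0,C>0$ with the following property. Consider a time interval, starting at $t_0$, on which $\sigma'=1$ and \eqref{eq:scale} holds with $r=|\sigma-T_j|^{1/2}\ge r_*>0$. Suppose that at time $t_0$ we have $L_h\le2L$ and
\[
 \eta:=r^{5/2}\E+J+h^2\le\eps_0\,r_*^{5/2}.
\]
Then the solution of \eqref{eq:scheme} exists on the whole interval and satisfies $r^{5/2}\E\le C\eta$ there.
\end{prop}

\begin{proof}
\emph{Step 1: the potential.} Let $\E$ be small, and rescale to $r=1$. We have $\bar u_t=u_t+\frac12e_t$ and $u_t\times e=\lambda f-\kappa\mu$. Thus \eqref{eq:F} and \eqref{eq:quad} give
\[
 F_t=f_s+\lambda F_s+b,\qquad\|b\|\lesssim\E^2+\|\zeta\|+\|e_t\times e\| .
\]
From \eqref{eq:vel} and $e_t\cdot\nu=V_h\cos\varphi+\lambda_h\sin\varphi-\kappa$ we get $\|e_t\|_\infty+\|e_t\cdot\nu\|\lesssim X+\E$. Hence $e_t\times e=(e_t\cdot\tau)f-(e_t\cdot\nu)\mu$ has norm $\lesssim\E(X+\E)$. Poincar\'e's inequality, applied twice on each element, gives $\|\zeta\|\lesssim H^2\|V_{hs}\|\lesssim H^2(1+X)$. Altogether $\|b\|\lesssim H^2+\E(\E+X)$.

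We integrate by parts and use $\lambda_s=\dot L/L+\kappa^2$:
\[
 \frac12\frac d{dt}\|F\|^2=\sum\Big[Ff+\frac12\lambda F^2\Big]_0^1-\int F_sf\,ds-\frac12\int\kappa^2F^2\,ds+\int Fb\,ds .
\]
Both $f$ and $\lambda$ are balanced. The boundary terms are therefore $\lesssim J(\|f\|_\infty+\|F\|_\infty)\lesssim J\E$. The second term is at most $C\E^3$ by \eqref{eq:quad}, and the third is non-positive. Undoing the scaling,
\begin{equation}\label{eq:Fineq}
 \frac d{dt}\|F\|^2\le Cr\,\E\,(J+h^2)+Cr^3\E^2(\E+X).
\end{equation}
Note that no term of order $\E^2$ appears.

\emph{Step 2: smoothing.} Let $Z=r^6\|z\|_h^2$. Since $|r'|=1/(2r)$, \eqref{eq:energy} gives $Z'+r^{-2}Z+\frac12r^3X^2\le Cr^3Y^2$. By \eqref{eq:int1} and \eqref{eq:int2} with a fixed small $\alpha$,
\begin{equation}\label{eq:Zineq}
 Z'+r^{-2}Z+\tfrac14r^3X^2\le Cr^{-2}\big(\|F\|^2+h^4\big).
\end{equation}

\emph{Step 3: conclusion.} Let $\bar\eta$ and $S$ be the suprema of $r^{5/2}\E+h^2$ and $\|F\|$ over $[t_0,t]$. Suppose that $\bar\eta\le\eps r_*^{5/2}$ with a small $\eps$. Then $L_h\le2L$ persists by \eqref{eq:int1}, and Steps 1 and 2 apply. By \eqref{eq:Zineq}, $Z$ decreases whenever it exceeds $C(S^2+h^4)$. With \eqref{eq:int1} this gives $\bar\eta\lesssim\eta+S$.

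On a time interval on which $r$ varies by at most a factor of two, \eqref{eq:Zineq} also gives $\int r^3X^2dt\lesssim\bar\eta^2$. Such an interval has length $\lesssim r^2$, so $\int r^{-2}X\,dt\lesssim\bar\eta\,r^{-5/2}$ on it. Summing a geometric series, $\int_{t_0}^tr^{-2}X\,dt'\lesssim\bar\eta\,r_*^{-5/2}$. Moreover $\int r^{-3/2}dt\lesssim1$ and $\int r^{-9/2}dt\lesssim r_*^{-5/2}$. We insert $\E\le\bar\eta r^{-5/2}$ in \eqref{eq:Fineq} and integrate:
\[
 \bar\eta^2\lesssim\eta^2+S^2\lesssim\eta^2+\eta\bar\eta+\bar\eta^3r_*^{-5/2}\le\eta^2+\eta\bar\eta+\eps\bar\eta^2 .
\]
For a fixed small $\eps$ we get $\bar\eta\le C\eta$. If $C\eps_0<\eps$, a continuation argument using Proposition~\ref{prop:ode} completes the proof.
\end{proof}

\subsection{Passing a surgery}

The configuration inserted by (S$_h$) is not close to the expander. The next lemma shows that it relaxes to it.

\begin{lem}\label{lem:model}
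Problem \eqref{eq:graph} with initial value $g$ has a smooth solution $G$ for all $t\ge0$, and $G(0,t)\ge c>0$. If $s$ is the arclength from $x=0$, the curvature of its graph satisfies
\begin{equation}\label{eq:modelscale}
 |\pd_s^m\kappa|\le C_m(1+s+\sqrt t)^{-1-m}.
\end{equation}
Furthermore $R^{-1/2}G(R^{1/2}x,R)\to U(x,1)$ in $C^\infty_{\rm loc}([0,\infty))$ as $R\to\infty$.
\end{lem}

\begin{proof}
The slope $p=G_x$ solves $p_t=(p_x/(1+p^2))_x$ with constant Dirichlet data. The initial data are smooth, and constant near $0$ and for $x\ge1$. By the maximum principle the equation is uniformly parabolic. The classical theory \cite[Ch.~V]{LSU} gives a global smooth solution, and local estimates for its derivatives in terms of $\sup|p|$ and the data. Applied at the scale $1+x+\sqrt t$, they yield $|\pd_x^mp|\le C_m(1+x+\sqrt t)^{-m}$, and hence \eqref{eq:modelscale}.

The difference of two solutions of \eqref{eq:graph} with bounded slopes solves a linear uniformly parabolic equation with a homogeneous Neumann condition. So the comparison principle holds. The function $c+x/\sqrt3$ is a stationary solution, and by \eqref{eq:template} it lies below $g$ for some $c>0$. Thus $G(0,t)\ge c$. Likewise $|G-U|\le\sup|g-\sqrt3x|$. The rescaled functions therefore converge uniformly, and by the derivative bounds smoothly.
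\end{proof}

Next we carry the potential through an event. Let $t_1$ be the time of the surgery and let $r$ be a fixed multiple of $h^{4/5}$. On a time interval $[t_1,t_2]$, which we call the \emph{layer}, let $\sigma'=1$, $\sigma(t_2)=T_j+r^2$ and $T_j-r^2\le\sigma(t_1)\le T_j$. In case (S) we require $\sigma(t_1)=T_j$.

The edges that exist on both sides of the event are called \emph{surviving}, and their ends at the event are called \emph{tips}. After two edges have merged, their common tip is kept at a fixed parameter value of the merged edge. On either network, $d$ is the arclength distance to the nearest tip, with $d=0$ on edges that do not survive. For $M\ge1$ put
\begin{align*}
 m_0&=r^{-\frac52}\|F\|+r^{-\frac32}\|f\|+r^{-\frac12}\|\varphi\| &&\text{on the surviving edges before surgery},\\
 m_{\rm out}&=r^{\frac12}\sup_{[t_1,t_2]}\big(\|\kappa_h\|+\|\kappa\|\big)+r^{-\frac12}\int_{t_1}^{t_2}\big(\|V_{hs}\|+\|\kappa_s\|\big)dt &&\text{on }\{d\ge Mr/2\},\\
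 m_{\rm in}&=r^{-1}\|f\|_\infty+\|\varphi\|_\infty+r^{\frac12}\|\kappa_h-\kappa\| &&\text{on $\{d\le2Mr\}$ at time }t_2 .
\end{align*}

\begin{lem}\label{lem:transfer}
Assume the following, with $C_1,C_2\ge1$.
\begin{itemize}
\item[(a)] Just before the surgery, $\|e\|_\infty+|\ell|\le C_1r$ on the surviving edges. The pieces that are removed and inserted have length at most $C_1r$, and $\int_{t_1}^{t_2}(\|u_{ht}\|_\infty+|L_h'|)\,dt\le C_1r$.
\item[(b)] Just before the surgery, $J\le C_2h^2$. In case {\rm(S)}, also $\|F\|_\infty+\|e\|_\infty\le C_2h^2$, and the surgery changes the area of each of the four adjacent sectors by at most $C_2h^2$.
\end{itemize}
If $M\ge M_0(C_1)$ and $h$ is small, then there is an area potential at time $t_2$ with $J\lesssim C_2h^2$ and
\[
 \E(t_2)\le C\big(m_0+m_{\rm out}+C_2h^2r^{-5/2}\big)+C_M\,m_{\rm in}.
\]
The constant $C$ depends on $C_1$ but not on $M$.
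\end{lem}

\begin{proof}
\emph{Outer part.} Cut the surviving edges of $\Gamma$ at distance $Mr$ from each tip. Cut those of $\Gamma_h$ at a distance $d_h(t)$ from the tip, where $d_h$ is affine in $t$. We choose it such that the cut points correspond to each other under the old parametrisations at $t_1$ and under the new ones at $t_2$. By (a), $d_h=Mr+O(r)$. Parametrise the remaining \emph{outer arcs} over $[0,1]$ with constant speed. This correspondence between the outer arcs is the old one at $t_1$ and the new one at $t_2$, since all three are affine in arclength.

Let $\Lambda(t)$ be the largest tangential speed of these parametrisations. For the exact flow, $\|u_t\|_\infty+|L_t|\lesssim|\sigma-T_j|^{-1/2}$. Together with (a) this gives $\int\Lambda\,dt\lesssim r$ and $|e|\lesssim r$. We continue $F$ on the outer arcs by \eqref{eq:F}. By \eqref{eq:kin1} and $f_t=e_t\cdot\nu-\theta_t\mu$,
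\begin{align*}
 |\theta_t|+|\theta_{ht}|&\lesssim|\kappa_s|+|V_{hs}|+\Lambda(|\kappa|+|\kappa_h|),\\
 |f_t|&\lesssim|\kappa|+|V_h|+\Lambda|\varphi|+r|\theta_t|,\\
 |F_t|&\lesssim|\varphi|+|\zeta|+r(|\kappa|+|V_h|)+\Lambda(|f|+r|\varphi|).
\end{align*}
On each element $\|V_h\|+h^{-1}\|\zeta\|\lesssim\|\kappa_h\|+h\|V_{hs}\|$. We take $L^2$ norms and integrate the three inequalities in time, one after the other. This shows that
\[
 r^{-\frac12}\|\varphi\|+r^{-\frac32}\|f\|+r^{-\frac52}\|F\|\lesssim m_0+m_{\rm out}
\]
on the outer arcs throughout the layer. The jumps at the junctions away from the event do not change.

\emph{Inner part.} At time $t_2$ extend $F$ up to the tips by integrating $F_x=\bar u_x\times e$. On a new edge, start from the value at one of the adjacent tips. On $\{d\le2Mr\}$ we have $|F_s|\lesssim|f|+|\varphi||e|\le C_Mr\,m_{\rm in}$. Comparing the values at distances $d$ and $d+Mr$ bounds the norm of $F$ on $\{0<d\le Mr\}$ by its norm on the outer arcs plus $C_Mr^{5/2}m_{\rm in}$. A new edge has length $\lesssim r$, so it obeys the same bound up to a constant factor. Finally, $r^{1/2}\|z\|\le r^{1/2}\|\kappa_h-\kappa\|+CH^2\lesssim m_{\rm in}+m_{\rm out}+H^2$.

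\emph{Jumps.} Consider two consecutive cut points around the event. Join them by the path $\gamma$ in $\Gamma$ that bounds the sector between them, with the sector on its left. Define $\gamma_h$ in $\Gamma_h$ in the same way. Let $\mathcal A=\int\bar u_x\times e\,dx$ be the signed area between the two paths; it does not depend on how they are parametrised. Put $D=[F]-\mathcal A$, where $[\,\cdot\,]$ is the difference between the two cut points. Whenever $F$ is defined along $\gamma$, $D$ is the sum of its jumps. We have $\mathcal A'=\int_{\gamma_h}V_h-\int_\gamma\kappa+[\bar u_t\times e]$, and so by \eqref{eq:F}
\begin{equation}\label{eq:D}
 D'=[\varphi]-\int_{\gamma_h}\kappa_h+\int_\gamma\kappa=\frac\pi3\,(k_h-k).
\end{equation}
Here $k_h$ and $k$ are the numbers of junctions on the paths. No multiple of $2\pi$ arises, since neither the surgery nor the event changes the total turning of a path, corners included. At the surgery $D$ increases by the area that the sector gains.

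In case (S), (b) gives $|D|\lesssim C_2h^2$ before and after the surgery, and $k_h=k$ in the layer. In case (V), $|D|\lesssim J$ before the surgery, and the surgery adds $A_h/n$, where $A_h$ is the area of the removed grain. Until the exact grain vanishes, \eqref{eq:D} equals $-\pi/3$ for $n=3$ and $-2\pi/3$ for $n=2$. By \eqref{eq:vN} this is $A'/n$ in both cases, $A$ being the area of the exact grain. Afterwards $D'=0$. The total change of $D$ is thus $(A_h-A)(t_1)/n$, which is $O(J)$.

All jumps at the tips at time $t_2$ are sums of at most three of the numbers $\pm D(t_2)$. They are therefore $\lesssim C_2h^2$. For $n=2$ we remove the jump inside the merged edge by adding a constant on one of its two parts. This changes $J$ and $\|F\|$ by $O(C_2h^2)$.
\end{proof}

\subsection{The error estimate}

\begin{teo}\label{th:main}
Let Assumption~\ref{ass} hold. There is $K_0$ such that for every $K\ge K_0$ there are $h_0,C>0$ with the following property. For $h\le h_0$, Problem~\ref{prob} has a solution on $[0,T]$. It undergoes exactly $j_0$ surgeries, at times $T_1^h<\dots<T_{j_0}^h$. They are well defined, and the $j$-th one is of the same type and acts on the same edge or grain as the $j$-th event of $\Gamma$. Moreover:
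\begin{itemize}
\item[(i)] $|T_j^h-T_j|\le Ch^2$ in case {\rm(S)}, and $\big|T_j^h+\frac{3\delta_2^2}{\pi(6-n)}-T_j\big|\le Ch^2$ in case {\rm(V)}.
\item[(ii)] The estimate \eqref{eq:mainintro} holds. In particular $\int_0^T\dH(\Gamma_h(t),\Gamma(t))\,dt\le Ch^2$.
\item[(iii)] On every compact subset of $[0,T]\setminus\{T_1,\dots,T_{j_0}\}$, with $C$ and $h_0$ depending also on this set,
\[
 \|u_h(t)-u(t)\|_{W^{1,\infty}}+h\,\|\kappa_h(t)-\kappa(t)\|_{L^2}\le Ch^2 .
\]
\item[(iv)] The areas of all grains are approximated up to $Ch^2$, uniformly for $t$ outside the intervals $[T_j^h,T_j]$ that belong to events of type {\rm(V)}.
\end{itemize}
\end{teo}

\begin{proof}
Fix a small $t_*>0$ such that the intervals $[T_j-2t_*,T_j+2t_*]$ are disjoint and the bounds of Section~\ref{sec:cont} hold on them. We show by induction that
\begin{equation}\label{eq:ind}
 |\sigma-t|+\|e\|_\infty+|\ell|+\|\varphi\|_\infty+\|z\|\lesssim h^2
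\end{equation}
at the times when $\sigma=T_j\pm t_*$. Recall that the constants do not depend on $K$; the bound $h_0$ may. By \eqref{eq:init} and \eqref{eq:err1}, \eqref{eq:ind} holds at $t=\sigma=0$.

\medskip\noindent
\emph{Step 1: smooth phases.} Away from the events, Corollary~\ref{cor:gron} with $r=1$ gives $\sup Y^2+\int X^2dt\lesssim h^4$. Then \eqref{eq:psi} and \eqref{eq:agmon} give $\|\varphi\|_\infty\lesssim h^2$. By \eqref{eq:vel}, $\|e_t\|_\infty+|\sigma'-1|\lesssim X+Y+\|\varphi\|_\infty$. Hence \eqref{eq:ind} propagates.

The same argument applies before a switching. At $\sigma=T_j-t_*$ we change $\sigma$ by $O(h^2)$ so that $L(\sigma)=L_h$ on the collapsing edge. This preserves \eqref{eq:ind}, and we are in the collapsing case. So \eqref{eq:ind} holds as long as that edge has length at least $h^2$. Since $|\sigma-t|\lesssim h^2$, it reaches this length at some time $t_1=T_j^h$. Since $\dot L\le-c_0$, both $\sigma(t_1)$ and $t_1$ equal $T_j+O(h^2)$.

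\medskip\noindent
\emph{Step 2: a switching.} We reset $\sigma(t_1)=T_j$. By Lemma~\ref{lem:reg} the errors $e$, $\ell$, $\varphi$ on the surviving edges remain $O(h^2)$. We normalise $F(0)=0$ on each of these edges, so that $\|F\|_\infty+J\lesssim h^2$.

Write $\delta=\delta_1$. Since $\|\kappa_h\|\lesssim1$, the four adjacent edges deviate from the cross by $O(\delta^{1/2})$ in angle and $O(\delta^{3/2})$ in position, up to the distance $4\delta$. So the connecting biarcs in (S$_h$) exist, and their curvature is $O(\delta^{-1/2})$. By the last condition in \eqref{eq:template}, each sector changes its area by $O(\delta^{5/2}+h^3/\delta)=O(h^2)$. This verifies hypothesis (b) of Lemma~\ref{lem:transfer}.

Let $R\ge1$, $r=\sqrt R\,\delta$ and $t_2=t_1+r^2$. We construct a reference at scale $\delta$ on $[t_1,t_2]$. Let $\Theta(s,t)$ be the tangent angle of the graph of $G$ minus $\pi/3$. Let $\chi(s)$ be a fixed cut-off function that equals $1$ near $0$ and has small support. Near each tip put
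\[
 \tilde\theta=\pm\chi(s)\,\Theta\big(s/\delta,(t-t_1)/\delta^2\big).
\]
Here $s=x\tilde L$ or $s=(1-x)\tilde L$ is the distance from the tip, and the sign is given by the reflection. Put $\tilde\theta=0$ elsewhere. Define $\tilde L$ by \eqref{eq:kin2}, whose right-hand side does not depend on $\tilde L$ here, with $\tilde L=L_h$ just after the surgery. The new edge then has the length $2\delta G(0,(t-t_1)/\delta^2)\ge2c\delta$.

By symmetry $\tilde\kappa$ is balanced. The time derivative of $\tilde\theta$ vanishes at the junctions, and the bounds of Definition~\ref{def:ref} follow from Lemma~\ref{lem:model}. The defect vanishes where $\chi$ is locally constant, and it is $O(\delta^{-1})$ elsewhere. So $\delta^{3/2}\|q\|\to0$ as $h\to0$. Just after the surgery also $Y\to0$. Indeed, the interpolating biarcs have a curvature error $o(\delta^{-1})$ on a length $O(\delta)$, and $\|\kappa_h\|\lesssim1$ on the rest of the network. Corollary~\ref{cor:gron} shows that, for fixed $R$, the solution exists up to $t_2$ and
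\begin{equation}\label{eq:layer}
 \sup Y^2+\delta^{-2}\int_{t_1}^{t_2}X^2\,dt\to0\qquad\text{as }h\to0 .
\end{equation}
We draw three conclusions from \eqref{eq:layer}, using \eqref{eq:vel} and \eqref{eq:psi}.

First, $\|\tilde\kappa\|_\infty+\|\tilde\lambda\|_\infty+|\tilde L'|\lesssim(\delta^2+t-t_1)^{-1/2}$ by \eqref{eq:modelscale}. Hence hypothesis (a) of Lemma~\ref{lem:transfer} holds for small $h$, with $C_1$ independent of $R$.

Second, \eqref{eq:scale} and \eqref{eq:modelscale} give $\limsup_{h\to0}m_{\rm out}\le CM^{-1/2}$, with $C$ independent of $R$.

Third, rescale by $1/r$ around $p_j$ and let $h\to0$. The angle $\theta_h-\tilde\theta$ changes by $o(1)$ during the layer, and the new junctions follow those of the model up to $o(\delta)$. So $\Gamma_h(t_2)$ converges to the network generated by $R^{-1/2}G(R^{1/2}\,\cdot\,,R)$, locally uniformly in position and in $H^1_{\rm loc}$ for the angle as a function of arclength. The exact network converges to the one generated by $U(\cdot,1)$. On the surviving edges $L_h/L\to1$. By Lemma~\ref{lem:model}, $\limsup_{h\to0}m_{\rm in}\to0$ as $R\to\infty$ for each $M$, and $L_h\le2L$ at time $t_2$ if $R$ is large.

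Finally $m_0\lesssim h^2r^{-5/2}=R^{-5/4}$. We choose first $M$ large, then $R$ large, and then $h$ small. Lemma~\ref{lem:transfer} then gives
\[
 r^{5/2}\E(t_2)+J+h^2\le\eps_0r^{5/2}=\eps_0R^{5/4}h^2 .
\]
Now Proposition~\ref{prop:multi} with $r_*=r$ applies until $\sigma=T_j+t_*$, and \eqref{eq:int1} yields \eqref{eq:ind} at that time.

\medskip\noindent
\emph{Step 3: a vanishing grain.} At $\sigma=T_j-t_*$ normalise $F(0)=0$ on every edge. By \eqref{eq:ind} the number $\eta$ of Proposition~\ref{prop:multi} is $\lesssim h^2=K^{-5/2}\delta_2^{5/2}$. The areas of the discrete and the exact grain differ by $O(h^2)$, and both obey \eqref{eq:vN}. So the time $t_1=T_j^h$ at which the former equals $\delta_2^2$ satisfies (i), and $\delta_2/3\le(T_j-\sigma(t_1))^{1/2}\le\delta_2$. For large $K$, Proposition~\ref{prop:multi} applies up to $t_1$ and gives $\E(t_1)\lesssim\eps:=K^{-5/2}$.

Put $r=\delta_2$, and let $h$ be so small that all terms $o(1)$ below are at most $\eps$. Rescale by $1/r$. By Assumption~\ref{ass} and \eqref{eq:int1}, $\Gamma_h(t_1)$ is locally within $C\eps$ in $C^1$ of the slice of $\mathcal M_n$ with area one. For this slice the centre is an admissible point $p$ in (V$_h$), and the biarcs are radial segments of some length $l$ with normals $\nu_k$. Moving $p$ by $v$ changes the area of the $k$-th part by $\frac l2v\cdot(\nu_{k+1}-\nu_k)$ to first order. This maps the admissible displacements isomorphically onto the $n$-tuples with sum zero. The areas of the parts are smooth functions of $p$, of the corners and the directions there, and of the areas between the sides and their chords. By the implicit function theorem, $p$ exists, is locally unique and lies within $C\eps r$ of $p_j$. The biarcs have curvature $\lesssim\eps/r$.

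The outer edges of $\mathcal M_n$ are straight. With \eqref{eq:scale} this gives $r^{1/2}\|\kappa\|=o(1)$ on the surviving edges at time $\sigma(t_1)$. So $r^{1/2}\|\kappa_h\|\lesssim\eps$ after the surgery. On $[t_1,t_2]$, where $\sigma(t_2)=T_j+r^2$, we use the trivial reference $\tilde\theta=0$, whose constant lengths are those of $\Gamma_h$ after the surgery. Then $z=\kappa_h$, $w=V_h$ and $q=0$. Corollary~\ref{cor:gron} and Lemma~\ref{lem:one} give
\[
 r^{\frac12}\sup\|\kappa_h\|+r^{-\frac12}\int_{t_1}^{t_2}\big(\|V_{hs}\|+\|\theta_{ht}\|\big)dt+r^{-1}\int_{t_1}^{t_2}\big(\|u_{ht}\|_\infty+|L_h'|\big)dt\lesssim\eps .
\]
So Lemma~\ref{lem:transfer} applies with a fixed $M$.

By \eqref{eq:agmon} the angle $\theta_h$ changes by $O(\eps)$ in the layer. After rescaling, both networks are therefore locally within $C\eps$ in $C^1$ of the same line or triod at time $t_2$, and their curvatures are $O(\eps)$ in $L^2$. This gives $m_{\rm in}\lesssim\eps$. The exact flow contributes $o(1)$ to $m_{\rm out}$, by the convergence to $\mathcal M_n$ on compact sets and by \eqref{eq:scale} outside them. Thus $m_0+m_{\rm out}\lesssim\eps$ as well, and
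\[
 r^{5/2}\E(t_2)+J+h^2\lesssim\eps\,\delta_2^{5/2}+h^2=2h^2 .
\]
For large $K$ the left-hand side is at most $\eps_0r^{5/2}$. Proposition~\ref{prop:multi} then yields \eqref{eq:ind} at $\sigma=T_j+t_*$.

\medskip\noindent
\emph{Step 4: conclusion.} There are finitely many events, and the constants in \eqref{eq:ind} do not depend on $K$. So one $K_0$ serves for all of them. No other surgery is triggered: all edges except the collapsing one in Step 1 have length $\gtrsim h^{4/5}$, and all grains except the vanishing one in Step 3 have areas bounded below. Statement (i) has been shown.

Where Proposition~\ref{prop:multi} was used we have $r=|\sigma-T_j|^{1/2}\gtrsim h^{4/5}$ and $\|e\|_\infty\lesssim r\E\lesssim h^2r^{-3/2}$. Replacing $\sigma$ by $t$ costs $O(h^2/r)$. In the layers $|t-T_j|\le Ch^{8/5}$, and both networks move by at most $Ch^{4/5}=Ch^2(h^{8/5})^{-3/4}$. Together with Step 1 this proves (ii). Statement (iii) follows from \eqref{eq:int1} and \eqref{eq:ind}, because $u_{hx}=L_h\tau_h$ and $\kappa_h=z+\Pi\kappa-\Pi(\lambda\rho)$.

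By \eqref{eq:ind} the errors in the areas are $O(h^2)$ in the smooth phases. By Proposition~\ref{prop:ode} they are constant while the two networks have the same graph. At a switching they change by $O(h^2)$, by (i) and Step 2. This proves (iv).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Discussion}\label{sec:rem}

\subsection{Order of convergence and impact of the thresholds}

The orders in Theorem~\ref{th:main}(iii) are optimal, since a piecewise linear angle cannot approximate $\theta$ to a higher order unless $\kappa_s\equiv0$.

It matters that an edge is switched at the length $h^2$ and not at the mesh size. With the threshold $h$, Step 1 of the proof shows that the first switching is early by a time of exact order $h$. By \eqref{eq:vN}, a grain that gains or loses a side then has an error of exact order $h$ in its area, and keeps it until the next event. Grains, on the other hand, can be removed while they are much larger than the mesh size. The reason is that rule (V$_h$) gives each neighbour exactly the share of the area that \eqref{eq:vN} would give it later.

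\subsection{Limits of the result}

The scheme uses no information on the times, places or types of the events. The bound $K_0$, however, depends on the solution, as does $h_0$. As in \cite{PS}, time is not discretised in the analysis, and the existence of the exact solution is assumed. We do not report numerical experiments.

Some restriction on the singularities is unavoidable in an error estimate, because the flow out of a junction of higher order is in general not unique \cite{MS,LMPS}. We do not claim that Assumption~\ref{ass} covers all cases with a unique continuation. Vanishing grains with fewer than two sides, simultaneous events, and collisions with the fixed end points are not treated here.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
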